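\documentclass{amsart}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{hyperref}

\swapnumbers
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}

\def\CC{\mathbb{C}}
\def\PP{\mathbb{P}}
\def\RR{\mathbb{R}}
\def\ZZ{\mathbb{Z}}
\def\HH{\mathbb{H}}
\def\DD{\mathbb{D}}
\def\bN{\mathbf{N}}
\def\calC{\mathcal{C}}
\def\calE{\mathcal{E}}
\def\calF{\mathcal{F}}
\def\calL{\mathcal{L}}
\def\calQ{\mathcal{Q}}
\def\frg{\mathfrak{g}}
\def\frn{\mathfrak{n}}
\def\frt{\mathfrak{t}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\gr}{\textup{gr}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\DM}{N_{\textup{DM}}}
\newcommand{\Firr}{F_{\textup{irr}}}

\title{Irregular Hodge Filtrations and Stability}
\author{Claude}
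\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the irregular Hodge filtration of an irreducible connection on a curve is, up to a shift, the unique maximizer of an explicit concave function defined algebraically from the connection. The singularities are arbitrary, and the result applies to every formally unitary rigid connection on the projective line. For $G$-connections on $\Gm$ with an elliptic isoclinic singularity it yields a closed formula. The maximum is attained for every irreducible formally unitary connection, whether or not it comes from Hodge theory, and the associated Hodge--de Rham spectral sequence degenerates as soon as one singularity is purely irregular.
\end{abstract}

\maketitle

\section{Introduction}
Deligne \cite{De07} proposed that connections with irregular singularities should carry Hodge filtrations indexed by real numbers. After work of Yu \cite{Yu14} and Esnault, Sabbah and Yu \cite{ESY17}, a general theory was built by Sabbah \cite{Sa18} and completed by Mochizuki \cite{Mo21}. If an irreducible connection underlies an irregular Hodge module, its irregular Hodge filtration is unique up to a shift \cite[Remark 0.6(4)]{Sa18}. The construction, however, passes through a family of harmonic metrics, and it does not say how to find the filtration from the differential equation.

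The question is most pressing for rigid connections on $\PP^1$. These underlie irregular Hodge modules whenever they are \emph{formally unitary}, that is, whenever all eigenvalues of their formal monodromies have absolute value one \cite[Theorem 0.7]{Sa18}. With regular singularities their Hodge numbers are given by an algorithm of Dettweiler and Sabbah \cite{DS13}. The irregular case was left open in \cite[Remark 0.8]{Sa18} and has been treated one family at a time: hypergeometric connections in \cite{CDS21, SY19, QX23}, certain rigid $G_2$-connections by Jakob and Reiter \cite{JR20}, and Frenkel--Gross connections by Qin, Sevenheck and Spacek \cite{QSS24}. Given a variety and a potential, Qin and Zhang \cite{QZ26} express the irregular Hodge numbers through classical limiting Hodge numbers. The arithmetic use of such computations is shown by \cite{FSY22}.

For regular singularities there is an answer that needs neither rigidity nor a geometric model. By Simpson \cite{Si90, Si10}, the Hodge filtration of an irreducible variation is the only Griffiths transverse filtration whose graded Higgs bundle is semistable; see \cite{CFW24} for the parabolic case. In this article we give an answer of the same kind for arbitrary singularities.

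\subsection{Results}
Let $X$ be a smooth connected projective complex curve with function field $K$, let $D\subset X$ be finite, and let $(V,\nabla)$ be an algebraic connection of rank $n$ on $U=X\setminus D$. All connections are assumed formally unitary.

Fix $p\in X$ with local coordinate $z$ and put $\partial=\nabla_{z\,d/dz}$. For a suitable $w=z^{1/e}$ there is a Levelt--Turrittin decomposition
\[V_p:=V\otimes\CC((w))=\bigoplus_q V_q,\qquad q\in w^{-1}\CC[w^{-1}],\]
where $\partial_q:=\partial-z\,dq/dz$ is regular on $V_q$. Write $\deg q$ for the pole order in $z$, with $\deg 0=0$. The \emph{levels} $s_1>\dots>s_m$ at $p$ are the positive numbers among the $\deg q$ and $\deg(q-q')$. Everything below remains true if finitely many positive elements of $\frac1e\ZZ$ are added to this list at points of $D$. Put $s_0=\infty$ and $s_{m+1}=0$. At a regular or nonsingular point, $m=0$. For $0\le j\le m$, a \emph{$j$-block} is the sum of the $V_{q'}$ with $\deg(q-q')\le s_{j+1}$, for some fixed $q$. We often omit $p$ from the notation.

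A \emph{norm} on $V_p$ is a function $N$ of the form $N(\sum c_ie_i)=\min(\ord c_i+N(e_i))$, where $\ord z=1$, $N(e_i)\in\RR$, and $(e_i)$ is a basis, which is then called orthogonal. Two norms have a common orthogonal basis, and we put $d(N,N')^2=\sum(N(e_i)-N'(e_i))^2$. The \emph{Deligne--Malgrange norm} $\DM$ is the norm for which the $V_q$ are mutually orthogonal, $\partial_q$ does not decrease $\DM$ on $V_q$, and the only eigenvalue of $\partial_q$ on the graded piece of index $a$ is $a$.

Let $F$ be a decreasing filtration of $V$ by subbundles, indexed by $\RR$. Put $F(v)=\max\{a: v\in F^a\}$ and $\|F\|^2=\sum_a a^2\operatorname{rk}\gr_F^aV$. A \emph{datum} $\bN$ consists of such a filtration and of norms $N_1,\dots,N_m$ on each $V_p$, subject to the following conditions.
\begin{enumerate}
\item[(A$_0$)] $\nabla F^a\subset F^{a-1}\otimes\Omega^1_U$ for all $a$.
\item[(A$_j$)] The $j$-blocks are mutually orthogonal for $N_j$, and $N_j(\partial_qv)\ge N_j(v)-s_j$ on the $j$-block containing $V_q$.
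\end{enumerate}
We always put $N_{m+1}=\DM$. A subspace of $V_K$ with basis $v_1,\dots,v_k$ has the parabolic degree $\sum_{p\in X}N_{p,1}(v_1\wedge\dots\wedge v_k)$. Using these degrees, set $\deg(F,N_1)=\sum_aa\,(\deg F^a-\deg F^{>a})$ and
\begin{equation}\label{eq: phi}
\Phi(\bN)=\deg(F,N_1)-\frac12\sum_{p\in D}\left(s_1\|F\|^2+\sum_{j=1}^m\frac{d(N_j,N_{j+1})^2}{s_j-s_{j+1}}\right).
\end{equation}
The \emph{shift} by $c\in\RR$ replaces $F$ by $F+c$ and $N_j$ by $N_j+cs_j$. It does not change $\Phi$.

We say that $V$ is \emph{of Hodge type} if it is the restriction to $U$ of the $\mathcal D$-module underlying an object of Sabbah's category $\mathrm{IrrMHM}(X)$. Its irregular Hodge filtration $\Firr$ is written as a decreasing filtration.

\begin{theorem}\label{thm: main}
Let $V$ be irreducible and of Hodge type. Then $\Phi$ has a unique maximizer up to shift, and the filtration of this maximizer is $\Firr$. In particular this holds for every formally unitary irreducible rigid connection on an open subset of $\PP^1$.
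\end{theorem}

Maximizers can be recognized by a semistability condition (Proposition \ref{prop: max}). This leads to a closed formula for a large class of $G$-connections.

Let $G$ be a connected semisimple group. A formal $G$-connection is \emph{elliptic isoclinic} of slope $\nu$ if over some $\CC((w))$ it takes the following form. It is $d+dq$, where $q\in w^{-1}\frt[w^{-1}]$ has degree $\nu$ and regular leading coefficient, $\frt$ being the Lie algebra of a maximal torus $T$. Moreover a generator of the Galois group acts through an element $\sigma\in N_G(T)$ with $\sigma^e=1$ and $\frt^\sigma=0$. See \cite{JY23} for rigid connections with such a singularity.

\begin{theorem}\label{thm: G}
Let $\calE$ be a $G$-connection on $\Gm$ which is regular singular at $0$ and elliptic isoclinic of slope $\nu$ at $\infty$. Let $R$ be a representation of $G$ such that $V=\calE(R)$ is irreducible and of Hodge type.
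\begin{enumerate}
\item Up to a shift, $\Firr^a$ is the part of slope $\ge\nu a$ in the Harder--Narasimhan filtration of the parabolic bundle $(V,\DM)$ on $\PP^1$.
\item Let $x$ be a rational cocharacter and give $t^k\frg_\alpha$ the degree $k+\alpha(x)$. Suppose that $\calE$ is $d+\sum_{i\le\nu}A_i\,dt/t$, with $A_i\in\frg[t]$ homogeneous of degree $i$. Suppose that the residue at $0$ is nilpotent and that $A_\nu$ is regular semisimple with anisotropic centralizer over $\CC((t^{-1}))$. Then, up to a shift, the jumps of $\Firr$ are the numbers $-\mu(x)/\nu$, where $\mu$ runs through the weights of $R$ with multiplicity.
\end{enumerate}
\end{theorem}

The main examples are the following. Here $h$ is the Coxeter number and $\check\lambda$ is the Kac cocharacter of a stable inner grading of order $r$.
\[\begin{array}{lccc}
 & x&\nu&\text{jumps}\\ \hline
\text{Frenkel--Gross connections \cite{FG09}}&\check\rho/h&1/h&-\mu(\check\rho)\\
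\theta\text{-connections \cite{Ch17}}&\check\lambda/r&1/r&-\mu(\check\lambda)\\
\text{Airy connections \cite{KS21}}&\check\rho/h&(h+1)/h&-\mu(\check\rho)/(h+1)
\end{array}\]
The first line is due to \cite{QSS24}. The $\theta$-connections of \cite[Theorem 1]{CY24} and the Airy connections \cite{Yi25} are Hecke eigenvalues, hence direct images of exponentially twisted intersection complexes. They are therefore of Hodge type by \cite[Corollary 0.5]{Sa18}. For $G_2$ and $r=2$ the multiplicities in the seven-dimensional representation are $2,3,2$, in agreement with the result of \cite{JR20} for the connection $\calE_4$.

Since $\Phi$ makes no reference to Hodge theory, it defines a filtration on other connections as well. Given a datum, let $\pi_j$ be the projector of $V_p$ onto the sum of the $V_q$ with $\deg q\le s_{j+1}$. Let $\calF^a$ be the coherent sheaf on $X$ of rational sections $v$ of $F^a$ such that
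\[N_{j+1}(\pi_jv)\ge as_{j+1}\qquad(0\le j\le m)\]
at every point, and let $\calC^a$ be the complex $\nabla:\calF^a\to\calF^{a-1}\otimes\Omega^1_X(D)$.

\begin{theorem}\label{thm: all}
Let $V$ be any irreducible formally unitary connection.
\begin{enumerate}
\item The function $\Phi$ attains its maximum.
\item If the formal connection at some point is irreducible, the maximizer is unique up to shift.
\item If the formal connection at some point has no regular part, then for every maximizer all the maps $\HH^i(X,\calC^a)\to H^i_{\textup{dR}}(U,V)$ are injective.
\end{enumerate}
\end{theorem}

For $V=(\mathcal O_U,d+df)$ the $\calC^a$ are the complexes of \cite{Yu14}, and (3) is Deligne's degeneration theorem.

\subsection{Outlook}
The segment from $\DM$ to $N_m$ defines a filtration on the nearby cycles of each exponential factor. This is a natural candidate for local Hodge data at an irregular point, cf. \cite[Remark 0.6(3)]{Sa18}. We do not study it here. Nor do we compare $\calF^\bullet$ with Sabbah's filtration at the points of $D$: Theorem \ref{thm: main} concerns the filtration on $U$.

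\subsection{Strategy}
In Section \ref{s: data} we show that $\Phi$ is concave and that its maximizers are the semistable data. We also describe what happens if there are two of them, and we prove Theorem \ref{thm: all}. In Section \ref{s: G} we check semistability for the filtration in Theorem \ref{thm: G}.

In Section \ref{s: harmonic} we rescale the connection by a parameter $\tau$. As $\tau\to0$, the harmonic metric on the circle $|z|=\tau^{1/s_j}$ degenerates to a norm $N_j$. The Chern--Weil formula shows that the resulting datum is semistable. A second maximizer would produce almost parallel projectors, and these are ruled out because the Stokes data do not depend on $\tau$.

Several ingredients have antecedents. The Chern--Weil argument is modelled on \cite{Si90}. Measuring a formal connection at points of the building, as in (A$_j$), is due to Bremer and Sage \cite{BS13}. For canonical filtrations as optimizers on buildings see \cite{Co17}. Harder--Narasimhan filtrations on the line of the rescaling parameter occur in \cite{SY15} and \cite[Chapter 3]{Sa18}.

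\subsection{Notations and preliminary results}
We call $[s_{j+1},s_j]$ the \emph{$j$-th edge}. A datum defines a path of norms $N_s$, $s\ge0$, on $V_p$, which passes through $N_j$ at $s=s_j$. On the edges with $j\ge1$ we interpolate linearly in a common orthogonal basis. For $s\ge s_1$ we put $N_s(e_i)=N_1(e_i)+(s-s_1)F(e_i)$ in a basis orthogonal for both $N_1$ and $F$. Norms and filtrations are extended to exterior powers.

For $0\ne v\in\Lambda^kV_p$ the function $s\mapsto N_s(v)$ is piecewise affine, and it is concave on each edge. Define $b_p(v)$ and $\kappa_{p,j}(v)$, for $1\le j\le m$, by
\[N_s(v)=b_p(v)+sF(v)\quad(s\gg0),\qquad \kappa_{p,j}(v)=s_j\Big(\frac{dN_s(v)}{ds}\Big|_{s_j+0}-\frac{dN_s(v)}{ds}\Big|_{s_j-0}\Big).\]
The number $b_p(v)$ depends only on the class of $v$ in $\gr_F$, and $\kappa_{p,j}(v)$ only on the leading term of $v$ for $N_j$.

We call $v$ \emph{horizontal at $s$} if $\partial v=\gamma v+v'$ with a scalar $\gamma$ and $N_s(v')>N_s(v)-s$. We call it \emph{horizontal at $\infty$} if $F(\nabla v)>F(v)-1$. It is \emph{$j$-decomposable} if it is a wedge product of vectors each lying in a $j$-block. A datum is \emph{semistable} if the following hold for all $k$.
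\begin{enumerate}
\item[(S$_0$)] $\sum_{p\in X}b_p(v)\le0$ for every decomposable $v\in\Lambda^kV_K$ horizontal at $\infty$.
\item[(S$_j$)] $\kappa_{p,j}(v)\le0$ for every $j$-decomposable $v\in\Lambda^kV_p$ horizontal at $s_j$.
\end{enumerate}
Condition (S$_0$) is Simpson's condition on the graded Higgs bundle $\gr_FV$, for the parabolic structure given by the $b_p$.

\begin{lemma}\label{lem: basic}
Shifts preserve $\Phi$. For $s$ on the $j$-th edge, the $j$-blocks are orthogonal for $N_s$, and $N_s(\partial_qv)\ge N_s(v)-s$ on the $j$-block containing $V_q$.
\end{lemma}
\begin{proof}
Let $\delta_p$ be the constant $N_1-\DM$ on $\Lambda^nV_p$, and let $\tr F$ be the sum of the jumps of $F$. By the residue theorem $(V,\DM)$ has degree zero. Hence the shift by $c$ adds $c\sum_p(\delta_p+s_1\tr F+ncs_1)$ both to $\deg(F,N_1)$ and to the term subtracted in \eqref{eq: phi}.

For the second claim, choose in each block a basis orthogonal at both ends of the edge. The claim becomes a set of inequalities for the orders of the matrix entries of $\partial_q$. These are affine in $s$ and hold at both ends.
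\end{proof}

\section{Semistable data}\label{s: data}
Let $\bN$ and $\bN'$ be data. Linear interpolation in common orthogonal bases, chosen block by block, gives a segment $\bN^t$, $0\le t\le1$. In such bases the conditions (A$_j$) are linear inequalities, so every $\bN^t$ is a datum. We compute $\Phi(\bN^t)$ for small $t\ge0$.

Let $(f_i)$ be a basis of $V_K$ orthogonal for $F$ and $F'$, ordered so that $F^t(f_i)$ is non-increasing in $i$ for small $t$. Two germs of segments in a building lie in a common apartment, and so do such a germ and a flag. Thus for each $p$ and $0\le j\le m$ there is a basis $(e^j_i)$ of $V_p$, made of vectors in $j$-blocks, which is orthogonal for $N^t_j$ and $N^t_{j+1}$ for all small $t$. Here $N_0^t$ is to be read as $F^t$. By Gram--Schmidt we can take $e^0_i\equiv f_i$ modulo the $f_l$ with $l<i$. Define vectors $g^j,h^j\in\RR^n$ by
\begin{align*}
F^t(e^0_i)&=F(e^0_i)+tg^0_i,\\
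N_j^t(e^j_i)&=N_j(e^j_i)+ts_jg^j_i&&(j\ge1),\\
N_{j+1}^t(e^j_i)&=N_{j+1}(e^j_i)+ts_{j+1}h^j_i&&(j<m),
\end{align*}
and put $h^m=g^m$. Then $g^0$ does not depend on $p$, and $h^{j-1}$ is a permutation of $g^j$. After shifting $\bN'$ we may assume that all entries are positive. For $c>0$ put
\[v_c=\bigwedge_{g^0_i>c}f_i,\qquad v_{p,j,c}=\bigwedge_{g^j_i>c}e^j_i.\]

\begin{lemma}\label{lem: expansion}
The vector $v_c$ is horizontal at $\infty$, and $v_{p,j,c}$ is horizontal at $s_j$. For small $t\ge0$ we have $\Phi(\bN^t)=\Phi(\bN)+t\Phi_1-\frac12t^2\Phi_2$, where
\[\Phi_1=\int_0^\infty\sum_p\Big(b_p(v_c)+\sum_{j=1}^m\kappa_{p,j}(v_{p,j,c})\Big)dc,\qquad \Phi_2=\sum_p\sum_{j=0}^{m-1}\frac{|g^j-h^j|^2}{s_{j+1}^{-1}-s_j^{-1}}.\]
Moreover $t\mapsto\Phi(\bN^t)$ is concave on $[0,1]$.
\end{lemma}
\begin{proof}
We use the following remark.
\begin{enumerate}
\item[($*$)] If $N^t(e')\ge N^t(e)+\text{const}$ for all small $t\ge0$, and $N^t(e)$ grows faster in $t$ than $N^t(e')$, then the inequality is strict at $t=0$.
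\end{enumerate}
Applied to the matrix entries of $\nabla$ and $\partial_q$, it gives the first assertion. Applied to the change of basis from $e^j$ to $e^{j-1}$, it shows that $v_{p,j,c}$ has, up to a scalar, the same leading term for $N_j$ as the wedge product of the $e^{j-1}_i$ with $h^{j-1}_i>c$. Likewise $v_c$ and $v_{p,0,c}$ have the same class in $\gr_F$.

Let $a^j_i$ be the slope of $N_s(e^j_i)$ on the $j$-th edge. We have
\begin{equation}\label{eq: bilinear}
\deg(F^t,N^t_1)=\sum_p\sum_iF^t(e^0_i)\,N^t_1(e^0_i).
\end{equation}
Hence the contribution of $p$ to the coefficient of $t$ is
\[\sum_ig^0_i\,b_p(e^0_i)+\sum_{j=1}^ms_j\big(\langle a^{j-1},h^{j-1}\rangle-\langle a^j,g^j\rangle\big).\]
By the previous paragraph this is the stated integral. The contribution of $p$ to $\Phi_2$ is
\[s_1|g^0|^2-2s_1\langle g^0,h^0\rangle+\sum_{j=1}^m\frac{|s_jg^j-s_{j+1}h^j|^2}{s_j-s_{j+1}}.\]
This telescopes to the stated expression, because $|h^{j-1}|=|g^j|$ and
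\[\frac{|sg-s'h|^2}{s-s'}=s|g|^2-s'|h|^2+\frac{ss'}{s-s'}|g-h|^2.\]

The same computation applies on either side of any $t_0\in[0,1]$. So $\Phi(\bN^t)$ is piecewise quadratic with concave pieces, and it remains to see that its derivative does not jump upwards at $t_0$. The squared distances are convex in $t$, since the building is a CAT(0) space, and $\|F^t\|^2$ is smooth. By \eqref{eq: bilinear}, a one-sided derivative of $\deg(F^t,N_1^t)$ at $t_0$ is the sum of those of $\deg(F^{t_0},N^t_1)$ and $\deg(F^t,N_1^{t_0})$.

Both functions are concave. For the first, note that $t\mapsto N^t_1(v)$ is concave on each $\Lambda^k$ and affine on $\Lambda^n$, and that proper steps of $F^{t_0}$ enter with positive coefficients. For the second, the degree of the span of $(f_i)_{i\in I}$ is a supermodular function of the set $I$, so its piecewise linear (Lov\'asz) extension to $\RR^n$ is concave.
\end{proof}

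\begin{prop}\label{prop: max}
A datum maximizes $\Phi$ if and only if it is semistable.
\end{prop}
\begin{proof}
If $\bN$ is semistable, then $\Phi_1\le0$ for every $\bN'$, and concavity gives $\Phi(\bN')\le\Phi(\bN)$.

Conversely, let $\bN$ be a maximizer and let $v$ be $j$-decomposable and horizontal at $s_j$. Up to a scalar, $v=\bigwedge_{i\in I}e_i$ for an $N_j$-orthogonal basis adapted to the $j$-blocks. Horizontality says that the inequalities (A$_j$) are strict for the matrix entries going from $I$ to its complement. We may therefore raise the $N_j(e_i)$, $i\in I$, by $\varepsilon s_j$ and still have a datum. For this variation $\Phi_1=\varepsilon\kappa_{p,j}(v)$, whence (S$_j$). Raising $F$ in the same way gives (S$_0$).
\end{proof}

\begin{prop}\label{prop: two}
Let $\bN$ and $\bN'$ be maximizers which are not shifts of each other. Then every $g^j$ is a permutation of $g^0$, and the entries of $g^0$ are not all equal. Moreover, for some $0<k<n$ there are a decomposable $v\in\Lambda^kV_K$, horizontal at $\infty$ with $\sum_pb_p(v)=0$, and at each $p$ decomposable vectors $v_0,\dots,v_m\in\Lambda^kV_p$ and $\varepsilon>0$, such that the following hold for $\bN$.
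\begin{enumerate}
\item $F(v-v_0)>F(v)$, and $N_j(v_j-v_{j-1})>N_j(v_j)$ for $j\ge1$.
\item On the $j$-th edge, $N_s(v_j)=b_p(v)+sF(v)$.
\item $\partial v_j=\gamma_jv_j+v'_j$ with $N_s(v_j')\ge N_s(v_j)-(1-\varepsilon)s$ on the $j$-th edge.
\end{enumerate}
\end{prop}
\begin{proof}
The function $\Phi(\bN^t)$ is constant, so $\Phi_1=\Phi_2=0$. Thus $g^j=h^j$ for all $p$ and $j$, which gives the first assertion. By semistability, $\sum_pb_p(v_c)$ and all the $\kappa_{p,j}(v_{p,j,c})$ are non-positive. They therefore vanish for almost all $c$. Choose such a $c$ between the smallest and the largest entry of $g^0$.

Put $v=v_c$ and $v_0=v_{p,0,c}$, and let $v_j$ be a scalar multiple of $v_{p,j,c}$ for which (1) holds. The function $N_s(v_j)$ is affine on the $j$-th edge, and the slopes match because the $\kappa_{p,j}$ vanish. This is (2).

Let $\gamma_j$ be the coefficient of $v_j$ in $\partial v_j$, in the basis given by $e^j$. The function $s+N_s(v'_j)-N_s(v_j)$ is concave on the edge, and non-negative by Lemma \ref{lem: basic}. Since $g^j=h^j$, remark ($*$) applies at both ends. So the function is positive at each end with $0<s<\infty$, and has positive slope at $\infty$ if $j=0$. This gives (3).
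\end{proof}

In particular a maximizer is determined by its filtration. Its norms are therefore invariant under the Galois groups of the extensions $\CC((w))/\CC((z))$.

\begin{proof}[Proof of Theorem \ref{thm: all}]
(1) Shift so that the lowest jump of $F$ is $0$. No proper step of $F$ is stable under $\nabla$, so consecutive jumps differ by at most $1$. Degrees of subbundles of $(V,\DM)$ are bounded above, and replacing $\DM$ by $N_1$ changes them by $O(\sum_pd(N_1,\DM))$. Hence $\Phi$ is bounded above, and along a maximizing sequence all $N_j$ stay at bounded distance from $\DM$.

For each member of the sequence choose a complete flag refining $F$ and, block by block, closed chambers containing the $N_j$. The datum is then given by finitely many bounded real weights. Only finitely many relative positions of the chambers and flags occur. After passing to a subsequence we may thus assume that the weights converge, that the conditions (A$_j$) are a fixed system of non-strict linear inequalities in the weights, and that
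\[\Phi=P(\text{weights})+\sum_i\delta_id_i.\]
Here $P$ is a fixed continuous function, the $\delta_i\ge0$ are the gaps between consecutive jumps, and the $d_i$ are the $\DM$-degrees of the steps of the flag. The $d_i$ lie in a discrete set bounded above, so we may assume that each is constant or tends to $-\infty$. In the latter case $\delta_i\to0$. Now put the limit weights on the flag and chambers of any one member. This is a datum on which $\Phi$ is at least the supremum.

(2) At such a point the $m$-blocks are lines permuted transitively by the Galois group. For two maximizers, Galois invariance forces all entries of $g^m$ to be equal. Now apply Proposition \ref{prop: two}.

(3) The union $\calC$ of the $\calC^a$ computes $H_{\textup{dR}}(U,V)$, because $\partial$ is bijective on the regular part modulo $\{\DM\ge0\}$. It suffices to show $\HH^0(\calC^a/\calC^{>a})=0$ and $\HH^2(\calC^a)=0$ for all $a$, since the former implies $\HH^0(\calC/\calC^a)=0$.

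Let $1\le j\le m$. On a $j$-block, $\partial_q$ lowers $N_{j+1}$ by at most $s_{j+1}<s_j$, and $N_j-N_{j+1}$ is bounded. So the operator of degree $-s_j$ which $\partial_q$ induces on the graded space of $N_j$ is nilpotent. This has two consequences.
\begin{enumerate}
\item[(a)] On $\im(\pi_{j-1}-\pi_j)$ the operator $\partial$ lowers $N_j$ by exactly $s_j$.
\item[(b)] $\kappa_{p,j}(u)\le0$ for every nonzero $u\in\im\pi_j$.
\end{enumerate}
For (b), if $N_j(\partial u)>N_j(u)-s_j$ we apply (S$_j$). Otherwise $N_s(\partial u)+s-N_s(u)$ is non-negative near $s_j$ and zero at $s_j$. Then $\kappa_{p,j}(u)\le\kappa_{p,j}(\partial u)$, and we conclude by induction using nilpotence.

A class in $\HH^0(\calC^a/\calC^{>a})$ is given by germs $v_p\in\calF^a_p$ with $\nabla v_p\in\calF^{>a-1}\otimes\Omega^1_X(D)$, all having the same image $v$ in $\gr^a_FV_K$. On the $j$-th edge put $\psi_j(s)=N_s(\pi_jv_p)-as$. This function is concave and non-negative, and $\psi_{j-1}(s_j)\le\psi_j(s_j)$. Call $s_j$ \emph{tight} if $\psi_{j-1}(s_j)=0$, and call $\infty$ tight if $v\neq0$. If the class is nonzero, then $\infty$ or some level at some point is tight.

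If $s_j$ is tight, (a) shows that $\pi_{j-1}v_p$ and $\pi_jv_p$ have the same leading term for $N_j$. By (b), $\psi_{j-1}$ and $\psi_j$ glue to a non-negative concave function with an interior zero. So both vanish identically, and the neighbours of $s_j$ among $\infty,s_1,\dots,s_m$ are tight. If $\infty$ is tight, then $b_p(v)\ge\psi_0\ge0$ for all $p$, and (S$_0$) forces $\psi_0=0$ for all $p$. Thus for a nonzero class every level at every point is tight. At a point without regular part this gives $\pi_mv_p\ne0$, which is absurd.

For $\HH^2$ we use the dual datum on $V^\vee$. It is a maximizer, since duality preserves $\Phi$. Put $c=1-a$. By Serre duality, a nonzero linear form on $\HH^2(\calC^a)$ is a nonzero map $\calF^{a-1}\to\mathcal O_X(-D)$, given by some $\varphi\in V^\vee_K$ such that $\nabla\varphi$ vanishes on $F^a$. Thus $F(\varphi)\le c$ and $F(\nabla\varphi)>c-1$, so $\varphi$ is horizontal at $\infty$. Clearly $b_p(\varphi)\ge0$ for $p\in U$. We show that $b_p(\varphi)>0$ for $p\in D$, which contradicts (S$_0$).

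The annihilator of an intersection of closed submodules under the residue pairing is the sum of their annihilators. Hence, modulo $F^{>c}$, we can write $\varphi=\varphi_0+\dots+\varphi_m$ in $V_p^\vee$ with $\varphi_j\in\im\pi_j$ and $N_{j+1}(\varphi_j)>cs_{j+1}$. Put $u_j=\varphi_j+\dots+\varphi_m$ and suppose $b_p(\varphi)\le0$. On the $0$-th edge the concave function $N_s(u_0)$ lies below its asymptote $b_p(\varphi)+sF(\varphi)\le cs$. So $u_0$ and $u_1$ have the same leading term for $N_1$. By (b), $N_s(u_1)$ continues $N_s(u_0)$ to a concave function, which stays below the same asymptote. Repeating this we reach $\DM(u_m)\le0$, whereas $\DM(\varphi_m)>0$.
\end{proof}

\section{Isoclinic connections}\label{s: G}
Let $\calE$ be a $G$-connection as in Theorem \ref{thm: G}, and let $V=\calE(R)$ for any representation $R$. We include $\nu$ among the levels at $\infty$, so that $s_1=\nu$.

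\begin{prop}\label{prop: HN}
Let $F^a$ be the part of slope $\ge\nu a$ of $(V,\DM)$, and let $N_j=\DM$ for all $j$. This is a semistable datum.
\end{prop}
\begin{proof}
A parabolic bundle on $\PP^1$ with two marked points is a sum of line bundles. So $V$ has a basis $(f_i)$ over $\CC[t^{\pm1}]$ which is orthogonal for $\DM$ at $0$ and $\infty$. If $f_i$ spans a line of degree $d_i$, then $F(f_i)=d_i/\nu$. The operator $\nabla_{t\,d/dt}$ does not lower $\DM$ at $0$, and lowers it by at most $\nu$ at $\infty$. A nonzero matrix entry $\gamma\in\CC[t^{\pm1}]$ from $f_i$ to $f_l$ therefore satisfies
\[0\ge\ord_0\gamma+\ord_\infty\gamma\ge d_i-d_l-\nu.\]
This is (A$_0$), and the other conditions (A$_j$) are clear.

The splitting also shows that $F$ is compatible with tensor operations, and that $\gr^a_F\Lambda^kV$ is semistable of slope $\nu a$. If $F(v)=a$, then $\sum_pb_p(v)+\nu a$ is the degree of the line spanned by $v$ in this bundle. This proves (S$_0$). For $j\ge2$ we have $\kappa_{\infty,j}=0$.

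It remains to check (S$_1$). Over $\CC((w))$ the norm $\DM$ is given by the lattice $R[[w]]$. On the fibres $R$ the filtration $F$ induces a $\sigma$-invariant tensor filtration of the representations of $G$. It is thus defined by a real cocharacter. Let $v$ be horizontal at $\nu$, with leading coefficient $\bar v\in\Lambda^kR$. Then $\kappa_{\infty,1}(v)=\nu F(\bar v)$, and $\bar v$ is an eigenvector of the leading coefficient $A$ of $q$.

We have $\sigma A=\zeta A$ with $\zeta^e=1$ and $\zeta\neq1$. Hence the nonzero vector
\[u=\prod_{i=0}^{e-1}\sigma^i\bar v\in\operatorname{Sym}^e\Lambda^kR\]
is fixed by $\sigma$ and killed by $A$. Suppose $F(\bar v)>0$. Then $F(u)>0$, so $u$ is unstable, and by \cite{Ke78} its stabilizer lies in a proper parabolic subgroup. The closed subgroup generated by $\sigma$ and $\exp(\CC A)$ is reductive, so it lies in a proper Levi subgroup. It then centralizes a nontrivial torus. This contradicts the regularity of $A$ together with $\frt^\sigma=0$.
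\end{proof}

\begin{lemma}\label{lem: weights}
For a connection of the form in Theorem \ref{thm: G}(2), a basis of weight vectors of $R$ splits $(V,\DM)$, and a vector of weight $\mu$ spans a line of degree $-\mu(x)$.
\end{lemma}
\begin{proof}
At $0$ the residue is nilpotent, so $\DM$ is given by the standard lattice. At $\infty$ put $z=1/t$ and use the frame $z^{\mu(x)}v_\mu$. In this frame the connection has a regular semisimple leading coefficient, of degree $\nu$. A Galois equivariant gauge transformation in $G(\CC[[w]])$ brings it to the form $d+dq+B\,dz/z$ with $B\in\frt^\sigma=0$. So this frame spans the lattice defining $\DM$.
\end{proof}

\section{Rescaling and harmonic bundles}\label{s: harmonic}
Let $V$ be irreducible and of Hodge type. We first recall the results of Sabbah and Mochizuki that we use.

The connection $V$ is the restriction to $\lambda=1$ of an integrable twistor module with twistor parameter $\lambda$. Its \emph{rescaling} is the pullback under $(\tau,\lambda)\mapsto\lambda/\tau$, which underlies a mixed twistor module on $X\times\CC_\tau$, localized along $\tau=0$. The rescaling is equivariant for $(\tau,\lambda)\mapsto(c\tau,c\lambda)$, and its restriction to $\lambda=\tau$ is $V$ with the operator $\tau\nabla$. By definition, the Rees modules of $\Firr$ are the restrictions to $\lambda=\tau$ of the steps of the Kashiwara--Malgrange filtration along $\tau=0$. See \cite[Chapter 2]{Sa18} and \cite[Section 1.4]{Mo21}.

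As $V$ is irreducible, the rescaling is pure over $U\times\CC^*$. There it comes from a wild harmonic bundle $(E,\bar\partial,\theta,h)$ by \cite[Theorem 19.1.3]{Mo11}. Write $E_\tau$ for the restriction to $U\times\{\tau\}$. The Higgs field has the form $\tau\theta_1+\mathcal U\,d\tau$ with $\theta_1,\mathcal U$ independent of $\tau$. Its eigenvalues are closed forms, so they are the $d(\tau u)$ with $u$ an eigenvalue of $\mathcal U$. The polar parts of the functions $u$ at $p$ are the exponential factors $q$ of $V$.

Near $(p,0)$ we use one chart with coordinates $(\xi,\eta)$ for each edge:
\[w=\eta,\quad\tau=\xi\eta^{es_1}\quad(j=0),\qquad w=\xi\eta,\quad\tau=\xi^{es_j}\eta^{es_{j+1}}\quad(1\le j\le m).\]
These are orbifold charts of a toric modification of the $(w,\tau)$-plane. The divisor $\xi=0$ of chart $j$ lies over the same divisor as $\eta=0$ in chart $j-1$. If we define $s$ by $|\tau|=|z|^s$, the region $|\xi|,|\eta|\le1$ of chart $j$ is where $s$ lies on the $j$-th edge.

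In chart $j$ the function $\tau(q-q')$ is holomorphic if $q$ and $q'$ belong to the same $j$-block. Otherwise it is a unit divided by a nonconstant monomial. These monomials are totally ordered by divisibility, and the same applies to the $\tau q$. Thus $E$ is an unramifiedly good wild harmonic bundle in each chart. Its irregular values are the $\tau q$, and its residues are nilpotent because the eigenvalues of $\theta$ are exact. In this situation \cite[Theorems 7.4.3, 7.4.5, 11.1.2 and 11.7.2]{Mo11}, and the construction of the twistor module there, give the following.
\begin{enumerate}
\item[(M1)] The pullback of the rescaling, localized along the boundary, carries the structure of a filtered bundle $\calQ_*$, holomorphic in $\lambda$. Along $U\times\{0\}$ the filtration is the Kashiwara--Malgrange filtration, up to a shift. For $\lambda\ne0$ it is the Deligne--Malgrange filtration.
\item[(M2)] Formally along the boundary, $\calQ_*$ is a direct sum of filtered bundles on which the $\lambda$-connection minus $d(\tau q)$ is logarithmic.
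\item[(M3)] At $\lambda=0$ the filtration is given by the growth of $h$. A frame compatible with it, normalized by the appropriate powers of $|\xi|$ and $|\eta|$, is orthonormal up to powers of logarithms.
\item[(M4)] The flat connection $\DD$ of the harmonic bundle, prolonged by the growth of $h$, is a good filtered flat bundle with irregular values $2\tau q$, and the same estimate for frames holds. Its filtration is the Deligne--Malgrange filtration, and its Stokes filtrations are those of $\calQ_*$ at $\lambda=1$.
\end{enumerate}

From now on $\tau\in(0,1]$. Put $\ell=2+|\log\tau|+|\log|z||$ near $D$, and $\ell=2+|\log\tau|$ on compact subsets of $U$. We write $A\lesssim B$ if $A\le C\ell^CB$ for a constant $C$, and $A\approx B$ if $A\lesssim B\lesssim A$. Near $D$ we measure forms in the metric $|dz/z|$. We may add nonsingular points to $D$ at any time, since this does not affect $\Phi$.

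\begin{prop}\label{prop: model}
There is a datum $\bN$ whose filtration is a shift of $\Firr$, and for small $\tau$ there are $C^\infty$ isomorphisms $V\cong E_\tau$, with the following property. For every convergent $0\ne v\in\Lambda^kV_p$, on a fixed punctured neighbourhood of $p\in D$,
\begin{equation}\label{eq: estimates}
|v|\approx|z|^{N_s(v)}\quad\text{where }\tau=|z|^s,\qquad|\bar\partial v|+|\theta v-\tau\nabla v|\lesssim\tau|v|.
\end{equation}
On compact subsets of $U$, a holomorphic section $v$ satisfies $|v|\lesssim\tau^{F(v)}$. Where its class in $\gr_F$ does not vanish, $|v|\approx\tau^{F(v)}$ and the second estimate holds.
\end{prop}
\begin{proof}
Restrict $\calQ_*$ to $\lambda=\tau$. This is a filtered bundle whose localization is the pullback of $V$. Let $F(v)$ be the parabolic order of vanishing of $v$ along $U\times\{0\}$, so that $F$ is a shift of $\Firr$. Let $N_j(v)$ be the order along $\xi=0$ in chart $j$, normalized by $\ord z=1$. By (M1), the order along $\eta=0$ in chart $m$ is $\DM$.

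The $\CC^*$-action lifts to each chart, after a finite covering of $\CC^*$. It preserves $\calQ_*$ for $\lambda\neq0$ by uniqueness of the Deligne--Malgrange filtration, hence everywhere by Hartogs' theorem. Averaging over the circle, we find at the origin of chart $j$ a compatible frame consisting of eigenvectors. An eigenvector is a power of $\xi$ times an invariant section, and invariant sections are convergent elements of $V_p$.

We thus obtain a basis $(e_i)$ of $V_p$ which is orthogonal at both ends of the $j$-th edge. Up to monomials it is a compatible frame near the origin, and by equivariance also along the exceptional divisors of the chart. The weight of $e_i$, the monomial in $|\xi|,|\eta|$ given by its two orders, is $|z|^{N_s(e_i)}$. In the same way, bases adapted to $F$ give compatible frames along $U\times\{0\}$. Condition (A$_0$) holds because $\tau\nabla$ preserves the filtration there.

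To prove (A$_j$), take $s$ in the interior of the $j$-th edge. Complete $\CC[\xi^{\pm1},\eta^{\pm1}]$ for the monomial valuation with $\ord z=1$ and $\ord\tau=s$. The resulting ring contains both $\CC[[\xi,\eta]]$ and $\CC((w))$. Over it $V$ has two decompositions stable under $\partial$: the one from (M2), and the one into $j$-blocks. On the summand $q$ of the first, $\tau\partial_q$ does not decrease $N_s$. On the block $q'$ of the second, $\tau\partial_{q'}$ does not decrease $\DM$. The component $\iota$ of the identity from the former to the latter satisfies
\[\tau z\frac{d(q-q')}{dz}\,\iota=\tau\partial_{q'}\circ\iota-\iota\circ\tau\partial_q.\]
If $q$ and $q'$ belong to different blocks, the scalar on the left has negative valuation, so $\iota=0$. The two decompositions therefore agree. Hence the $j$-blocks are orthogonal for $N_s$, and $N_s(\partial_qv)\ge N_s(v)-s$ on them. Letting $s\to s_j$ gives (A$_j$).

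It remains to construct the isomorphisms. Near each point over $\tau=0$, choose a compatible frame of $\calQ_*$ in which the $\lambda$-connection is $\operatorname{diag}(d(\tau q))$ plus a logarithmic operator preserving the filtration. Such a frame is obtained by approximating the decompositions (M2) to high order along the polar divisor. Using this frame both at $\lambda=\tau$ and at $\lambda=0$ gives a local holomorphic filtered isomorphism $T_\alpha$ from the pullback of $V$ to $E$.

The connection matrices at $\lambda=\tau$ and $\lambda=0$ differ by $\tau$ times a filtered logarithmic matrix. With (M3), this gives \eqref{eq: estimates} for $T_\alpha$ and the $e_i$, hence for all $v$. On overlaps, $T_\alpha=T_\beta(1+\tau B)$ with $B$ filtered. Now put $T=\sum\chi_\alpha T_\alpha$ for a partition of unity on the modification, averaging over the sheets of the charts. For small $\tau$ this is an isomorphism with the same norm estimate. The estimate for $\theta T-T\tau\nabla$ is linear in $T$, and $\bar\partial T=\sum_\alpha\bar\partial\chi_\alpha\,(T_\alpha-T_\beta)$ is of size $\tau$.
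\end{proof}

Write $\DD=\DD'+\DD''$ on $E_\tau$, where $\DD''=\bar\partial+\theta$. For a nowhere vanishing smooth section $v$ of $\Lambda^kE_\tau$, let $\alpha(v)$ and $\beta(v)$ be the norms of the components of $\DD''v$ and $\DD'v$ orthogonal to $v$, divided by $|v|$. By the Gauss--Codazzi and Hitchin equations, the line spanned by $v$ has curvature $\alpha^2-\beta^2$, for a suitable normalization of the norm on forms. Computing this curvature in the frame $v$ gives, for compactly supported $\chi$,
\begin{equation}\label{eq: CW}
\int\chi\beta^2=\int\chi\alpha^2+\int\log|v|\,\Delta\chi+O\Big(\int|d\chi|\frac{|\bar\partial v|}{|v|}\Big).
\end{equation}
If $v$ is decomposable and $\Pi$ is the orthogonal projector onto the corresponding subbundle, then $|\DD\Pi|\le C(\alpha+\beta)$.

We use two conventions. Sections involving $w$ are multivalued, and integrals and projectors are averaged over the branches. Formal sections are truncated at a high order, which does not affect the inequalities between norms that we use.

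We also need the following computation. Suppose $|v|\approx|z|^b\tau^a$ on an annulus on which $\log|z|$ ranges over an interval of length $L$. Let $\chi$ increase from $0$ on the inner to $1$ on the outer boundary, as a fixed function of the rescaled variable $\log|z|/L$. Integration by parts gives
\begin{equation}\label{eq: flux}
\int\log|v|\,\Delta\chi=-2\pi b+O(\max\log\ell/L).
\end{equation}

\begin{prop}\label{prop: ss}
The datum of Proposition \ref{prop: model} is semistable.
\end{prop}
\begin{proof}
Let $v$ be horizontal at $s_j$. By continuity it is horizontal on an interval around $s_j$. Then \eqref{eq: estimates} gives $\alpha(v)\lesssim\tau^\varepsilon$, for some $\varepsilon>0$, on the corresponding annulus. Let $\chi\geq 0$ be a fixed function of $s$, equal to $1$ near $s_j$ and supported close to $s_j$. The intercepts of $N_s(v)$ to the right and to the left of $s_j$ differ by $-\kappa_{p,j}(v)$. So \eqref{eq: CW} and \eqref{eq: flux}, with $L$ of the order of $|\log\tau|$, give
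\[0\le-2\pi\kappa_{p,j}(v)+o(1)\qquad(\tau\to0).\]

Let $v\in\Lambda^kV_K$ be horizontal at $\infty$. Enlarge $D$ so that $v$ is holomorphic on $U$ with nowhere vanishing class in $\gr_F$. For small $\delta>0$ we have $\alpha(v)\lesssim\tau^\varepsilon$ outside the discs $|z|<\tau^{2\delta}$, and $|v|\approx|z|^{b_p(v)}\tau^{F(v)}$ on the annuli $\tau^{2\delta}\le|z|\le\tau^\delta$. Cutting off on these annuli gives $0\le-2\pi\sum_pb_p(v)+o(1)$.
\end{proof}

Fix $M>0$ with $Ms_m>1$ at every point with $m\ge1$. Let $U_\tau$ be the complement in $X$ of the discs $|z|<\tau^M$ around $D$.

\begin{lemma}\label{lem: projectors}
Let $\Pi_\tau$ be uniformly bounded smooth endomorphisms of $E_\tau$ over $U_\tau$ with $\|\DD\Pi_\tau\|_{L^2}=O(\tau^\varepsilon)$ for some $\varepsilon>0$. Suppose that on a fixed disc $B\subset U$ they are projectors of rank $k$. Then $k=0$ or $k=n$.
\end{lemma}
\begin{proof}
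The $\DD$-flat sections over $U\times(0,1]$ form a local system $\calL$ on $U$. By (M4) it is the local system of $V$, and its Stokes filtrations are those of $V$ for every $\tau$. At each irregular point choose a small closed sector $\Sigma$ strictly between any two consecutive Stokes directions. Let $\frn_\Sigma$ be the space of flat endomorphisms over $\Sigma$ which strictly lower the Stokes filtration. We claim that for $u\in\frn_\Sigma$,
\begin{equation}\label{eq: flat}
|u|\lesssim1\ \text{ on }\Sigma\times(0,1],\qquad|u|=O(\tau)\ \text{ on }|z|=\tau^M.
\end{equation}

Take the closure of $\Sigma\times(0,1]$ in the real blow-ups of the charts. Near a boundary point $y$, the formal decomposition in (M4) lifts to a flat one by sectorial asymptotics \cite[Chapter 3]{Mo11}. Accordingly $u=\sum u_{qq'}$, where $|u_{qq'}|\approx|e^{-2\tau(q-q')}|$ for the nonzero components and $|u|\approx\max|u_{qq'}|$. On $\Sigma$ the real part of $q-q'$ has constant sign and is comparable to $|q-q'|$. So $|u|\lesssim1$ near $y$ if and only if no nonzero component has $\tau(q-q')$ polar at $y$ with negative real part. Call such a $y$ good. This is an open condition.

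For a fixed direction in $\Sigma$, the boundary points over $\tau=0$ form a path from $s=0$ to $s=\infty$, continuing along $U\times\{0\}$. If $\tau(q-q')$ has a pole at a point of this path, it has one at all earlier points and along $\eta=0$ in chart $m$. So a point is good if it is a limit of earlier good points, or of good points on that divisor. The points of that divisor with $\tau>0$ are good by the definition of $\frn_\Sigma$. Hence all boundary points are good, and compactness gives the first estimate. Along $\eta=0$ in chart $m$ all components of $u$ decay, so $|u|\lesssim\exp(-c\tau|z|^{-s_m})$ nearby, with $c>0$. This gives the second estimate.

Below, $\varepsilon>0$ may decrease from line to line. On compact subsets of $U$, the metric $h$ on $\calL$ is $\approx$ a fixed metric. Let $\bar\Pi_\tau\in\operatorname{End}\calL(B)$ be the average of $\Pi_\tau$ over $B$ in a flat frame. By the Poincar\'e inequality, $\Pi_\tau-\bar\Pi_\tau=O(\tau^\varepsilon)$ in $L^2$ on any fixed compact part of the universal covering of $U$. Hence $[\bar\Pi_\tau,\gamma]=O(\tau^\varepsilon)$ for a finite set of generators $\gamma$ of the monodromy group.

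For $u\in\frn_\Sigma$, integrate $d\tr(\Pi_\tau u)=\tr(\DD\Pi_\tau\cdot u)$ along rays starting at $|z|=\tau^M$, and average over the rays of $\Sigma$. The area of $\Sigma\cap U_\tau$ is $O(|\log\tau|)$, so \eqref{eq: flat} gives $\tr(\bar\Pi_\tau u)=O(\tau^\varepsilon)$.

These are finitely many linear conditions on $\bar\Pi_\tau$, independent of $\tau$. An exact solution commutes with the monodromy and preserves all Stokes filtrations. By the Riemann--Hilbert correspondence it is an endomorphism of $V$, hence a scalar. So $\bar\Pi_\tau$ is a scalar up to $O(\tau^\varepsilon)$. Since $\tr\bar\Pi_\tau=k$ and $\tr\bar\Pi_\tau^2\to k$, we get $k^2/n=k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: main}]
By Propositions \ref{prop: ss} and \ref{prop: max}, the datum $\bN$ of Proposition \ref{prop: model} is a maximizer. Suppose there is another one which is not a shift of it. Take $k$, $v$ and the $v_j$ from Proposition \ref{prop: two}, and enlarge $D$ as in the proof of Proposition \ref{prop: ss}.

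We use the section $v$ outside fixed small discs around $D$, and $v_j$ on the annulus where $s$ lies on the $j$-th edge. Number all these sections as $u_i$. Choose a partition of unity $(\chi_i)$ for these regions, with transitions on annuli of bounded modulus and with bounded derivatives. Finally cut off at each $p\in D$ on the annulus $L\le-\log|z|\le2L$, where $L=\tau^{-\delta}$ and $\delta>0$ is small.

By Proposition \ref{prop: two}(3) and \eqref{eq: estimates}, we have $\alpha(u_i)\lesssim\tau^\varepsilon$ on the support of $\chi_i$, for some $\varepsilon>0$ independent of $\delta$. By (1) we have $|u_i-u_l|\lesssim\tau^\varepsilon|u_i|$ on overlaps. Now sum \eqref{eq: CW} over $i$. On the transition annuli $\sum\Delta\chi_i=0$, so their contributions cancel up to an error $\lesssim\tau^\varepsilon$. By (2) and \eqref{eq: flux}, the final cut-off at $p$ contributes $-2\pi b_p(v)+O(\log L/L)$. Since $\sum_pb_p(v)=0$, and since $\ell$ and the total area are $O(L)$, we obtain
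\[\sum_i\int\chi_i\big(\alpha(u_i)^2+\beta(u_i)^2\big)=O\big(\tau^\varepsilon L^C+\log L/L\big)=O(\tau^{\delta/2})\]
if $\delta$ is small enough.

Let $\Pi_i$ be the orthogonal projector defined by $u_i$ and put $\Pi_\tau=\sum\chi_i\Pi_i$. On $U_\tau$ we have $\sum\chi_i=1$, and $|\Pi_i-\Pi_l|\lesssim\tau^\varepsilon$ on overlaps. Hence $\|\DD\Pi_\tau\|_{L^2(U_\tau)}$ is bounded by a positive power of $\tau$. Away from $D$ the endomorphism $\Pi_\tau$ is a projector of rank $k$ with $0<k<n$. This contradicts Lemma \ref{lem: projectors}.

The statement on rigid connections now follows from \cite[Theorem 0.7]{Sa18}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: G}]
The datum of Proposition \ref{prop: HN} is a maximizer by Proposition \ref{prop: max}. By Theorem \ref{thm: main} its filtration is a shift of $\Firr$, which is (1). Lemma \ref{lem: weights} then gives (2).
\end{proof}

\end{document}
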